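\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}
\title[]{Limiting V-states with corners for the generalized surface quasi-geostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the generalized SQG equations with $\alpha\in]0,1[$ have rotating patches, and also stationary patches, with corners. They are reached by global bifurcation from the annulus, for every sufficiently large order of symmetry. The opening of the corners is an explicit angle which tends to $\pi/2$ as $\alpha\to0$ and to $0$ as $\alpha\to1$. The only other singularities that can appear along the branches are right-angled self-crossings, and these are excluded for small $\alpha$. The same angle is forced at a singular tip of a monotone simply connected V-state, which therefore cannot be a cusp.
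\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with singular relative equilibria of the generalized surface quasi-geostrophic equation (gSQG)
\begin{equation}\label{sqg}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=-\nabla^\perp(-\Delta)^{-1+\frac\alpha2}\theta,\qquad (t,z)\in\RR\times\RR^2 .
\end{equation}
We work in the range $\alpha\in]0,1[$, between the Euler equations ($\alpha=0$) and the SQG equation ($\alpha=1$). The operator $(-\Delta)^{-1+\frac\alpha2}$ is the convolution with $\frac{C_\alpha}{2\pi}|z|^{-\alpha}$, where $C_\alpha=\frac{\Gamma(\alpha/2)}{2^{1-\alpha}\Gamma(1-\alpha/2)}$. Let $D$ be a bounded open set whose boundary is a finite union of $C^1$ arcs. It is called a V-state with angular velocity $\Omega$ if the relative stream function
\begin{equation}\label{rel}
(-\Delta)^{-1+\frac\alpha2}\chi_D+\frac\Omega2|z|^2,
\end{equation}
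which is of class $C^{2-\alpha}$, is constant on each connected component of $\partial D$. By the divergence theorem, the characteristic function of $e^{i\Omega t}D$ is then a global weak solution of \eqref{sqg}.

For the Euler equations, $m$-fold V-states close to the disc were computed by Deem and Zabusky \cite{DZ} and constructed by Burbea \cite{Bur}, see also \cite{HMV}. Those close to an annulus were obtained in \cite{HHMV}. For the gSQG equation the bifurcation from the disc is due to Hassainia and Hmidi \cite{HH} when $\alpha<1$, and to Castro, C\'ordoba and G\'omez-Serrano \cite{CCG} when $\alpha\geq1$. The doubly connected case was solved by de la Hoz, Hassainia and Hmidi \cite{HHH}. Set
$$
\Lambda_n(b)\triangleq\frac1b\int_0^{+\infty}J_n(bt)J_n(t)\frac{dt}{t^{1-\alpha}},\qquad \Theta_n\triangleq\Lambda_1(1)-\Lambda_n(1),
$$
where $J_n$ is the Bessel function. They proved that for large $m$, curves of $m$-fold V-states leave the annulus $\{b<|z|<1\}$ at the two roots $\Omega=\Omega_m^{\pm}(b)$ of
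\begin{equation}\label{disp}
\big(\Omega-\Theta_m+b^2\Lambda_1(b)\big)\big(\Omega+b^{-\alpha}\Theta_m-\Lambda_1(b)\big)+b^2\Lambda_m^2(b)=0 .
\end{equation}
This was extended to $\alpha=1$ by Renault \cite{Ren}. G\'omez-Serrano \cite{GS} then constructed the non-radial stationary patches that had been observed numerically in \cite{HHH}.

All these theorems are local, and a central question is what lies at the far end of the branches. For the Euler equations, numerical and formal arguments \cite{WOZ,Over} predict limiting V-states with right angles. Hassainia, Masmoudi and Wheeler \cite{HMW} continued Burbea's branches globally and conjectured that they reach such patches. Wang, Zhang and Zhou \cite{WZZ} showed that the singular points of a Lipschitz V-state are right angles. Very recently Huang, Tong and Zheng \cite{HTZ} constructed Euler V-states with right angles for $m\geq12$. Their proof is a direct fixed point argument, and it leaves open whether these patches lie on the branches.

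Much less is known for $\alpha>0$. The experiments of \cite{HHH} show sharpening tips and boundaries that almost touch themselves, and they suggest the formation of cusps. The nature of the limiting V-states is raised there as an open problem, for both topologies. Jeon and Jeong \cite{JJ}, in their study of the evolution of corner-like patches, observed that an infinite sector with a certain critical opening is formally steady. To our knowledge, no bounded V-state with a corner has been constructed for $\alpha>0$, and no branch has been shown to reach a singular patch.

Our purpose is to do both, for all $\alpha\in]0,1[$. Let $\beta_\alpha$ be the unique solution in $]0,\pi[$ of
\begin{equation}\label{angle}
\cos\beta=\alpha\,(\sin\beta)^{1-\alpha}\int_\beta^\pi(\sin t)^\alpha\,dt .
\end{equation}
A boundary point of a V-state is called \emph{regular} if the gradient of \eqref{rel} does not vanish there, so that the boundary is locally a $C^{2-\alpha}$ arc. It is a \emph{corner} if the boundary is locally made of two arcs, $C^1$ up to this point, which meet at an angle in $]0,\pi[$. It is a \emph{crossing} if the boundary is locally made of two $C^1$ arcs which cross at a right angle. The main result is the following.

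\begin{theorem}\label{main}
Let $\alpha\in]0,1[$. There exist $N\in\mathbb N$ and $c_0>0$ with the following property. For each $m\geq N$ and each $\Omega$ with $|\Omega|\le c_0/m$, there is a family $\mathcal C$ of connected $m$-fold V-states with angular velocity $\Omega$, which is compact and connected for the distance $|D\triangle D'|$, and such that:
\begin{enumerate}
\item $\mathcal C$ contains an annulus $\{bR<|z|<R\}$ which is a limit of non-radial elements of $\mathcal C$, and $R^\alpha\Omega\in\{\Omega_m^\pm(b)\}$.
\item $\mathcal C$ contains a V-state with exactly $m$ corners, located at the points $e^{i(2k+1)\pi/m}$. At each of them the complement of the patch fills a sector of opening $\beta_\alpha$.
\item Every element of $\mathcal C$ has either these $m$ corners or no corner. Its other boundary points are regular, with the possible exception of finitely many crossings.
\item If $\alpha\le\alpha_0$, where $\alpha_0>0$ is an absolute constant, there are no crossings, and every element of $\mathcal C$ is a doubly connected domain bounded by two Jordan curves.
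\end{enumerate}
\end{theorem}

The local part of the proof applies to simply connected patches as well, with no restriction on the symmetry.

\begin{theorem}\label{tips}
Let $\alpha\in]0,1[$, $m\geq2$ and $\Omega\geq0$. Let $D=\{re^{i\varphi};\ 0\le r<R(\varphi)\}$, where $R$ is positive, continuous, even, $\frac{2\pi}m$-periodic and strictly decreasing on $[0,\frac\pi m]$. Assume that \eqref{rel} is constant on $\partial D$. Then the tip $z=R(0)$ is either a regular point, or a corner at which $D$ fills a sector of opening $\beta_\alpha$.
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item One has $0<\beta_\alpha<\frac\pi2$. Moreover \eqref{angle} gives $\beta_\alpha\to\frac\pi2$ as $\alpha\to0$, and $\beta_\alpha^{1-\alpha}\to\frac12$ as $\alpha\to1$. The angle is about $81^\circ$, $37^\circ$ and $0.1^\circ$ for $\alpha=0.1$, $0.5$ and $0.9$. The last value is consistent with the cusp-like shapes reported in \cite{HHH}, although Theorem \ref{tips} forbids true cusps. Equation \eqref{angle} expresses the steadiness of an infinite sector, so the angle itself goes back to \cite{JJ}. What is proved here is that it is forced and that it is attained.
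\item The value $\Omega=0$ is allowed. Hence there are stationary gSQG patches with corners, connected to an annulus through stationary patches. By contrast, smooth stationary Euler patches are radial \cite{GPSY}.
\item For every $\alpha\in]0,1[$, some connected family of regular doubly connected elements of $\mathcal C$ contains the annulus and has a singular V-state in its closure, see Section \ref{geom}. For $\alpha\le\alpha_0$ this limiting V-state has exactly $m$ singular points, all of them corners.
\item We indicate what is not proved. The threshold $N$ is not explicit, and $\mathcal C$ is not shown to be a curve. For $\alpha>\alpha_0$ we do not exclude that small additional holes detach through crossings before the corners are reached. Finally, Theorem \ref{tips} does not assert that the branches issued from the disc develop a singular tip.
\end{enumerate}
\end{remarks}

Let us describe the proof of Theorem \ref{main}. The main obstacle is the lack of a priori bounds far from the annulus. We obtain them for annuli of thickness of order $1/m$. As $m\to\infty$ the problem becomes one for a periodic layer. If the two sides of the layer lie on the same level of the stream function, the method of moving planes shows that it is symmetric and that it can degenerate only by pinching at its necks. For the Euler equations this scenario was found numerically in \cite{PW,SS}. A pinched layer has crossings and no corners. The key point is that the two sides of a curved layer with small angular velocity must lie on \emph{different} levels. They can then no longer meet. The inner boundary alone reaches the stagnation point in the neck, and it forms a corner there. We follow the solutions up to this point with a level set formulation and the fixed point index. The normalization of the stream function by a stagnation point resembles that of \cite{HTZ}.

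The singular points are analyzed by blow-up, with a monotonicity formula of Weiss type \cite{Weiss}. This strategy was used for Euler V-states in \cite{WZZ}, and for minimizers of the fractional unstable obstacle problem by Allen and Smit Vega Garcia \cite{AS}. Our solutions are not minimizers, so the non-degeneracy estimate of \cite{AS} is not available. We rule out cusps by testing the equation along the axis of symmetry.

The paper is organized as follows. Section \ref{sec2} sets up the equations, and Section \ref{sec3} gathers some tools. Section \ref{sec4} classifies the singular points and proves Theorem \ref{tips}. The periodic layer is studied in Section \ref{sec5}, and Theorem \ref{main} is proved in Section \ref{sec6}.

\medskip
{\bf Notation.} We identify $\RR^2$ with $\CC$, and we set $\TT=\RR/2\pi\mathbb Z$ and $K(z)=|z|^{-\alpha}$. The letters $c,C$ denote positive constants whose value may vary. From now on the factor $\frac{C_\alpha}{2\pi}$ is absorbed in the unit of time, except in Section \ref{bifpt}.

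\section{Boundary equations}\label{sec2}

If $(D,\Omega)$ is a V-state, so is $(\kappa D,\kappa^{-\alpha}\Omega)$ for $\kappa>0$. We shall work near the circle of radius $m$ and dilate by $1/m$ at the end.

\subsection{The kernel}
For $2\le m\le\infty$ we use the area preserving coordinates
$$
Z_m(x,y)\triangleq\sqrt{m^2+2my}\;e^{ix/m}\quad(y>-m/2),\qquad Z_\infty(x,y)\triangleq y+ix .
$$
Sets which are $m$-fold symmetric, or $2\pi i$-periodic if $m=\infty$, are identified with subsets of the cylinder $x\in\TT$. Define
$$
G_m(x,y,y')\triangleq\sum_{j}K\big(Z_m(x+2\pi j,y)-Z_m(0,y')\big)-\gamma_m,\qquad
\gamma_m\triangleq\sum_{j\neq0}K\big(Z_m(2\pi j,0)-Z_m(0,0)\big),
$$
where $-m/2<j\le m/2$. For $m=\infty$ the two series are subtracted term by term. For finite $m$ we have $\gamma_m\asymp m^{1-\alpha}$, and
$$
\psi[\rho](x,y)\triangleq\iint G_m(x-x',y,y')\rho(x',y')\,dx'dy'
$$
differs from $K*\rho$ by a constant. We also set
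$$
P_m(x,x',y,y')\triangleq G_m(x-x',y,y')-G_m(x+x',y,y').
$$

\begin{lemma}\label{kernel}
Let $L\geq1$ and $\Sigma=\TT\times[-L,L]$.
\begin{enumerate}
\item For $4L\le m\le\infty$ and $0\le\rho\le1$ supported in $\Sigma$, the functions $\psi[\rho]$ are uniformly bounded in $C^{2-\alpha}(\Sigma)$, and $\|\nabla\psi[\rho]\|_{L^\infty(\Sigma)}\le C\|\rho\|_{L^1}^{(1-\alpha)/2}$. If $m_n\to m$ and $\rho_n\rightharpoonup\rho$, the corresponding potentials converge in $C^1(\Sigma)$. Moreover $\int_\TT|G_m-G_\infty|\,dx\to0$ as $m\to\infty$, uniformly for $|y|,|y'|\le L$.
\item For $2\le m\le\infty$ and $x,x'\in]0,\pi[$ we have $P_m>0$. If $x,x'\in[\frac\pi4,\frac{3\pi}4]$ and $|y|,|y'|\le L$, then $P_m\geq c>0$ uniformly for large $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf(1)} For $|x|\le\pi$ and $j\neq0$, the two distances appearing in the $j$-th terms of $G_m$ and $\gamma_m$ are comparable to $|j|$ and differ by $O(1)$. The difference of these terms is therefore $O(|j|^{-1-\alpha})$, and so are its first two derivatives. Hence $|\nabla^kG_m|\le C(|x|+|y-y'|)^{-\alpha-k}$ for $k\le2$. By dominated convergence, $G_m\to G_\infty$ locally in $C^1$ away from the singularity. The assertions follow from the classical estimates for weakly singular kernels.

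{\bf(2)} Write $K(z)=c\int_0^\infty t^{-\alpha/2}\frac{e^{-|z|^2/4t}}{4\pi t}\,dt$. By the method of images,
$$
P_m=c\int_0^\infty t^{-\alpha/2}p_t\big(Z_m(x,y),Z_m(x',y')\big)\,dt,
$$
where $p_t>0$ is the Dirichlet heat kernel of the sector, or the strip, $\{0<x<\pi\}$. For the last assertion, $P_m$ is uniformly large near $(x,y)=(x',y')$, and elsewhere it converges uniformly to $P_\infty>0$.
\end{proof}

A set of the form $D=\{|x|<\vartheta(y)\}$, with $x\in[-\pi,\pi]$ and $0\le\vartheta\le\pi$, is called \emph{monotone}. It is \emph{non-radial} if $0<\vartheta<\pi$ on a set of positive measure. For such a set,
\begin{equation}\label{psix}
-\partial_x\psi[\chi_D](x,y)=\int P_m\big(x,\vartheta(y'),y,y'\big)\,dy'>0,\qquad 0<x<\pi .
\end{equation}

\subsection{Level set formulation}
Let $\mathcal R$ be the set of the functions $0\le\rho\le1$ on $\Sigma$ which are even in $x$ and non-increasing for $x\in]0,\pi[$. It is convex, and compact for the weak topology, which coincides on $\mathcal R$ with that of $H^{-1}$. Every $\rho\in\mathcal R$ is an average of characteristic functions of monotone sets. Thus $\partial_x\psi[\rho]<0$ for $0<x<\pi$, unless $\rho$ is independent of $x$. For $\rho\in\mathcal R$ we set
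$$
A\triangleq\int_\Sigma\rho,\qquad\lambda\triangleq\partial_y\psi[\rho](\pi,0),\qquad \Psi[\rho]\triangleq\psi[\rho]-\psi[\rho](\pi,0)-\lambda y .
$$
The function $\Psi$ vanishes with its gradient at $q\triangleq(\pi,0)$, and $\Psi(x,0)\geq0$. Since $\frac12|Z_m|^2=\frac12m^2+my$, it is, up to a constant, the relative stream function for the angular velocity $-\lambda/m$. Given $\mu,\delta,\eps\geq0$, let
$$
\Phi\triangleq\Psi[\rho]+\eps(1+\cos x),\qquad \ell(y)\triangleq\begin{cases}\mu,&y\le0,\\ \mu+\delta,&y>0.\end{cases}
$$

\begin{definition}
The triple $(\mu,\delta,\rho)$ is an $\eps$-solution if $\Phi\le-\ell$ on $\{|y|=L\}$ and, almost everywhere in $\Sigma$, $\rho=1$ on $\{\Phi>-\ell\}$ and $\rho=0$ on $\{\Phi<-\ell\}$. A $0$-solution is simply called a solution.
\end{definition}

The parameter $\delta$ is the difference between the levels of the two sides of the patch. The parameter $\mu$ will be the continuation parameter, and the inner boundary passes through $q$ when $\mu=0$. The term in $\eps$ is auxiliary. We now show that $\delta$ controls the angular velocity.

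\begin{lemma}\label{balance}
For any solution, $\lambda A=2\pi\delta$ if $m=\infty$. For finite $m\geq4L$,
$$
\lambda A=2\pi\delta-\frac{\alpha\gamma_m}{2m}A^2+O(1/m).
$$
\end{lemma}

\begin{proof}
On each half of $\Sigma$ we have $\rho\,\partial_y\Psi=\partial_y(\Psi+\ell)^+$ almost everywhere. Since $\Psi(x,0)\geq0$, integration gives $\int\rho\,\partial_y\Psi=-2\pi\delta$. By the symmetry of the kernel this reads
$$
\lambda A=2\pi\delta+\frac12\iint\rho(x,y)\rho(x',y')\,(\partial_y+\partial_{y'})G_m(x-x',y,y').
$$
The last integrand vanishes if $m=\infty$. For finite $m$, let $s$ be the distance between two points of radii $r,r'$ and angular separation $\varphi$. From $\partial_y=\frac mr\partial_r$ we get
$$
(\partial_y+\partial_{y'})s^{-\alpha}=-\frac{\alpha m}{rr'}\,s^{-\alpha}\Big(1-(1+\cos\varphi)\frac{(r-r')^2}{s^2}\Big).
$$
We sum over $j$ and use $rr'=m^2+O(m)$. For $|x|\le\pi$ this gives
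$$
(\partial_y+\partial_{y'})G_m(x,y,y')=-\frac{\alpha\gamma_m}m+O\big(m^{-1}(|x|+|y-y'|)^{-\alpha}\big),
$$
and the result follows.
\end{proof}

\begin{lemma}\label{mass}
There is $A_0=A_0(\alpha,L)>0$ such that, for large $m$, every $\eps$-solution with $\eps>0$ satisfies $A\geq A_0$.
\end{lemma}

\begin{proof}
Since $\partial_x\Phi<0$ for $0<x<\pi$, $\rho$ is the characteristic function of a monotone set $\{|x|<\vartheta(y)\}$. Let $J=[\frac\pi4,\frac{3\pi}4]$, $a=|\{\vartheta\in J\}|$ and $V=\|\partial_y\Psi\|_{L^\infty(\Sigma)}$. By \eqref{psix} and Lemma \ref{kernel}, $-\partial_x\Phi\geq ca+\eps/2$ on $J\times[-L,L]$. As $\Phi(\frac\pi2,0)>0$, there is $y_0\in[-L,0[$ with $\Phi(\frac\pi2,y_0)=-\mu$. Then $\vartheta(y)\in J$ for all $y\in[-L,0]$ such that $V|y-y_0|<\frac\pi4(ca+\eps/2)$. Hence
$$
a\geq\min\Big(L,\frac{\pi(ca+\eps/2)}{4V}\Big).
$$
So either $a\geq L$ or $V>\pi c/4$. In the first case $A\geq\pi L/2$. In the second we use $V\le CA^{(1-\alpha)/2}$.
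\end{proof}

\section{Tools}\label{sec3}

\subsection{A continuation theorem}
We use the fixed point index on compact convex sets, with its normalization, excision and homotopy properties \cite[Section 11]{Am}. We also need the following form of the Leray--Schauder principle, due to Browder \cite{Br}.

\begin{theorem}\label{browder}
Let $\mathcal X$ be a compact convex subset of a Banach space, let $\mathcal T:[0,\mu_1]\times\mathcal X\to\mathcal X$ be continuous, and let $\mathcal U$ be relatively open in $[0,\mu_1]\times\mathcal X$. Assume that $\mathcal T(\mu,\zeta)\neq\zeta$ on the relative boundary of $\mathcal U$, and that the index of $\mathcal T(\mu_1,\cdot)$ on the slice $\mathcal U_{\mu_1}$ is not zero. Then $\{(\mu,\zeta)\in\mathcal U;\ \mathcal T(\mu,\zeta)=\zeta\}$ contains a compact connected set which meets both $\{\mu=0\}$ and $\{\mu=\mu_1\}$.
\end{theorem}

\subsection{Basic integrals}
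For $\chi\in L^\infty(\CC)$ we define the potential with its affine part at the origin removed,
$$
\cN[\chi](\xi)\triangleq\int_\CC\cN(\xi,\eta)\chi(\eta)\,d\eta,\qquad
\cN(\xi,\eta)\triangleq|\xi-\eta|^{-\alpha}-|\eta|^{-\alpha}-\alpha|\eta|^{-\alpha-2}\,\xi\cdot\eta .
$$
The integral converges absolutely, and $\cN[\chi]$ is locally bounded in $C^{2-\alpha}$ in terms of $\|\chi\|_{L^\infty}$. Let
$$
I(\phi)\triangleq\int_0^\infty\big(|e^{i\phi}-t|^{-\alpha}-t^{-\alpha}\big)\,dt,\qquad Q(\phi)\triangleq I(\phi)\sin\phi,\qquad S_a\triangleq\{|\arg\eta|<a\}.
$$
The function $I$ is even, $2\pi$-periodic and strictly decreasing on $[0,\pi]$. Integrating the identity
$$
\partial_t\big[(t-\cos\phi)|e^{i\phi}-t|^{-\alpha}\big]=(1-\alpha)|e^{i\phi}-t|^{-\alpha}+\alpha\sin^2\phi\,|e^{i\phi}-t|^{-\alpha-2}
$$
and substituting $t=\cos\phi-\sin\phi\cot s$ in the last term, we find
\begin{equation}\label{Iform}
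(1-\alpha)I(\phi)=\cos\phi-\alpha(\sin\phi)^{1-\alpha}\int_\phi^\pi(\sin s)^\alpha\,ds,\qquad 0\le\phi\le\pi .
\end{equation}
In particular $|I|\le\frac1{1-\alpha}$, and $I$ has exactly one zero in $[0,\pi]$. This zero is $\beta_\alpha$, and it lies in $]0,\frac\pi2[$.

\begin{lemma}\label{sectors}
We have $\cN[1]=0$, and for $0\le a\le\pi$,
\begin{align}
(2-\alpha)\,\cN[\chi_{S_a}](e^{i\phi})&=Q(\phi+a)-Q(\phi-a),\label{sec-a}\\
\partial_{\xi_2}\cN[\chi_{S_a}](e^{i\phi})&=\cos a\,\big(I(\phi+a)-I(\phi-a)\big).\label{sec-b}
\end{align}
Moreover, if $a,a'\in]0,\frac\pi2[$ and $\cN[\chi_{S_a}+\chi_{-S_{a'}}]$ vanishes on the edges of both sectors, then $a=a'=\frac\pi4$.
\end{lemma}

\begin{proof}
By the divergence theorem,
$$
\nabla\cN[\chi_{S_a}](e^{i\phi})=-\int_{\partial S_a}\big(K(e^{i\phi}-\eta)-K(\eta)\big)\nu\,d\sigma(\eta)=ie^{-ia}I(\phi+a)-ie^{ia}I(\phi-a).
$$
This gives \eqref{sec-b}. It gives \eqref{sec-a} too, because the potential is homogeneous of degree $2-\alpha$. Taking $a=\pi$ we get $\cN[1]=0$.

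For the last assertion we may assume $e\triangleq a-a'\geq0$. Since $Q$ is odd and $2\pi$-periodic, the two conditions read
$$
Q(2a)-Q(\pi-a-a')+Q(\pi-e)=0,\qquad Q(2a')-Q(\pi-a-a')-Q(\pi-e)=0 .
$$
Hence $Q(2a)-Q(2a')=-2Q(\pi-e)$. Suppose $e>0$. By \eqref{Iform}, the right-hand side is strictly larger than $\frac{2\sin e\cos e}{1-\alpha}$. On the other hand, $I$ decreases and $|\cos(a+a')|\le\cos e$, so that
$$
Q(2a)-Q(2a')\le(\sin2a-\sin2a')I(2a')=2\cos(a+a')\sin e\,I(2a')\le\frac{2\sin e\cos e}{1-\alpha}.
$$
Thus $a=a'$. The conditions now reduce to $I(2a)=I(\pi-2a)$, that is $a=\frac\pi4$.
\end{proof}

The next lemma will be used to exclude cusps.

\begin{lemma}\label{test}
There are $\sigma\in]1,2-\alpha[$ and $\tau,c>0$ such that, for all $T>0$ and all $\eta\neq0$ with $|\eta_2|\le\tau|\eta_1|$,
$$
\kappa_T(\eta)\triangleq\int_0^Tt^{-1-\sigma}\cN(t,\eta)\,dt\ \geq\ c\,|\eta|^{-\alpha-\sigma}\,\chi_{\{\eta_1>0,\ |\eta|\le2T\}} .
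$$
\end{lemma}

\begin{proof}
By homogeneity we may take $|\eta|=1$. Suppose that $\tau$ is small, and that $\eta_1<0$ or $T\le\frac12$. Then $t\mapsto|t-\eta|^{-\alpha}$ is convex on $[0,T]$, and so $\cN(t,\eta)\geq0$ there.

It remains to bound $\kappa_T(\eta)$ from below for $\eta$ near $1$ and $T\geq\frac12$. The function $\cN(t,1)=|1-t|^{-\alpha}-1-\alpha t$ is positive on $]0,1[$ and decreasing on $]1,\infty[$. It changes sign only once, and hence $\kappa_T(1)\geq\min(\kappa_{1/2}(1),\kappa_\infty(1))$. For $\sigma=2-\alpha$, the substitution $t=1/s$ gives
$$
\kappa_\infty(1)=\int_0^\infty\big(s|s-1|^{-\alpha}-s^{1-\alpha}-\alpha s^{-\alpha}\big)\,ds=\frac1{(1-\alpha)(2-\alpha)}>0 .
$$
By continuity we can fix $\sigma\in]1,2-\alpha[$ with $\kappa_\infty(1)>0$. We conclude because $\eta\mapsto\cN(\cdot,\eta)$ is continuous from the unit circle into $L^1(t^{-1-\sigma}dt)$.
\end{proof}

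\section{Singular points of the boundary}\label{sec4}

Let $2\le m\le\infty$ and let $D$ be a non-radial monotone set. We assume that $D$ is bounded if $m<\infty$. If $m=\infty$ we assume that it lies in a strip $\{|y|\le L\}$, and we take $\Omega=0$. In this section $\Psi=\psi[\chi_D]+\frac\Omega2|z|^2$. Let $p=(x_p,y_p)$ be a critical point of $\Psi$, different from the center of rotation. By \eqref{psix}, $x_p$ is $0$ or $\pi$. We set
$$
(H,v,\omega)\triangleq\begin{cases}(D,\ \Psi-\Psi(p),\ \Omega),&x_p=0,\\ (\CC\setminus D,\ \Psi(p)-\Psi,\ -\Omega),&x_p=\pi.\end{cases}
$$
Let $\xi=\xi_1+i\xi_2$ be Euclidean coordinates centered at $p$, with the $\xi_1$-axis pointing towards decreasing $y$. Since $v$ and $\nabla v$ vanish at $p$ and $\cN[1]=0$, we have in both cases
\begin{equation}\label{vform}
v(\xi)=\cN[\chi_H](\xi)+\frac\omega2|\xi|^2 .
\end{equation}

\begin{proposition}\label{local}
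Assume that
\begin{equation}\label{sign}
2\omega+\alpha^2\int_H|\eta|^{-2-\alpha}\,d\eta\in\ ]0,+\infty].
\end{equation}
\begin{enumerate}
\item[(i)] Suppose that $H=\{v>0\}$ almost everywhere near $p$. Then near $p$ the set $\{v=0\}$ consists of two $C^1$ arcs crossing at a right angle. Moreover $H/r$ converges locally in measure to $\{|\xi_2|<|\xi_1|\}$ as $r\to0$.
\item[(ii)] Suppose that $H=\{v>0,\ y<y_p\}$ almost everywhere near $p$. Then near $p$ the set $\{v=0,\ y\le y_p\}$ consists of two arcs, $C^1$ up to $p$, which enclose a sector of $H$ of opening $\beta_\alpha$.
\end{enumerate}
In both cases $\nabla v\neq0$ on these arcs away from $p$.
\end{proposition}

\begin{proof}
We use the coordinates $(x,s)$, where $x$ is now measured from $x_p$ and $s=y-y_p$. In both cases $H$ is a monotone set $\{|x|<\vartheta(s)\}$. Since $P_m$ is invariant under $(x,x')\mapsto(\pi-x,\pi-x')$, the quantity $-\partial_xv$ is given by the integral in \eqref{psix}. In particular $v(x,0)<0$ for small $x\neq0$. Therefore $g\triangleq v\chi_H$ is Lipschitz near $p$, and $\nabla g=\chi_H\nabla v$.

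\smallskip
{\it Step 1: blow-up limits are homogeneous.} We use the Caffarelli--Silvestre extension \cite{CS} and the Weiss functional of \cite{ALP,AS}. We give the computation, since $v$ is not a minimizer. For $X=(\xi,\xi_3)$ with $\xi_3\geq0$, define $\cN(X,\eta)$ by replacing $|\xi-\eta|$ with $|X-(\eta,0)|$. Set
$$
U(X)=\cN[\chi_H](X)+\frac\omega2\Big(|\xi|^2-\frac2\alpha\xi_3^2\Big).
$$
This function is $C^{2-\alpha}$ up to $\xi_3=0$, and it vanishes with its gradient at the origin. For $\xi_3>0$ it is smooth and satisfies $\operatorname{div}(\xi_3^{\alpha-1}\nabla U)=0$. As $\xi_3\to0$,
\begin{equation}\label{neu}
-\xi_3^{\alpha-1}\partial_3U=\alpha\xi_3^\alpha\int_H|X-(\eta,0)|^{-\alpha-2}\,d\eta+\frac{2\omega}\alpha\xi_3^\alpha\longrightarrow2\pi\chi_H(\xi),
\end{equation}
boundedly and almost everywhere. Let $U_r(X)=r^{\alpha-2}U(rX)$, define $v_r$ and $g_r$ in the same way, and put
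$$
w_r=r\partial_rU_r=X\cdot\nabla U_r-(2-\alpha)U_r .
$$
Denote by $B^+$, $S^+$ and $B'$ the unit half-ball, the unit half-sphere and the unit disc, and set
$$
W(r)=\int_{B^+}\xi_3^{\alpha-1}|\nabla U_r|^2-4\pi\int_{B'}g_r-(2-\alpha)\int_{S^+}\xi_3^{\alpha-1}U_r^2 .
$$
We have $r\partial_rg_r=\chi_{H/r}w_r$. Restrict the first and third integrals to $\{\xi_3>\epsilon\}$, differentiate in $r$, integrate by parts, integrate again in $r$ and let $\epsilon\to0$. By \eqref{neu}, the term on $\{\xi_3=\epsilon\}$ cancels the contribution of $g_r$. We obtain
$$
W(r_2)-W(r_1)=2\int_{r_1}^{r_2}\frac{dr}r\int_{S^+}\xi_3^{\alpha-1}w_r^2
$$
for small $r_1<r_2$. The function $W$ is bounded, so this integral converges at $r_1=0$.

Any sequence $r\to0$ has a subsequence along which $\chi_{H/r}\rightharpoonup\chi$ and $U_r\to\cN[\chi]$ in $C^1_{\rm loc}$. By the above, the limit is homogeneous of degree $2-\alpha$. By the analogue of \eqref{neu}, $\chi$ is homogeneous of degree $0$.

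\smallskip
{\it Step 2: classification of the limits.} Let $v_0=\cN[\chi]$ on $\CC$. The function $\chi$ is even in $\xi_2$ and non-increasing in $|\xi_2|$. It vanishes on $\{v_0<0\}$. In case (i) it equals $1$ on $\{v_0>0\}$. In case (ii) it equals $1$ on $\{v_0>0,\ \xi_1>0\}$ and vanishes on $\{\xi_1<0\}$.

Suppose first that $\chi$ equals a constant $\chi_\pm$ on each half-plane $\{\pm\xi_1>0\}$. If $\chi_+>\chi_-$, then \eqref{sec-a} gives $v_0(1)=\frac{2(\chi_+-\chi_-)}{2-\alpha}Q(\frac\pi2)<0$. This forces $\chi_+=0$, which is absurd. The case $\chi_->\chi_+$ is symmetric. Hence $\chi$ is constant and $v_0=0$.

Otherwise, write $\chi$ as the average of its level sets, which are of the form $S_a\cup(-S_{a'})$ with $a,a'\in[0,\frac\pi2]$. Then \eqref{sec-b} shows that $\partial_{\xi_2}v_0<0$ for $\xi_2>0$. So $\{v_0=0\}$ is negligible, and $\chi=\chi_{S_a}+\chi_{-S_{a'}}$ for a single pair $(a,a')\neq(0,0)$. As $v_0<0$ on $\{\xi_1=0\}\setminus\{0\}$, we have $a,a'<\frac\pi2$. By continuity $v_0$ vanishes on the edges of the non-empty sectors.

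In case (ii) we have $a'=0$, so $Q(2a)=0$ and $2a=\beta_\alpha$. In case (i), $a'=0$ would give $v_0(-1)=-\frac2{2-\alpha}Q(\pi-a)>0$, a contradiction. Likewise $a\neq0$, and Lemma \ref{sectors} yields $a=a'=\frac\pi4$.

In each case there are thus only two possible limits, one of which is $0$. The set of limit points of $v_r$ in $C^1_{\rm loc}$ is connected, so $v_r$ converges as $r\to0$. In the next two steps we assume that the limit is $0$, that is
\begin{equation}\label{deg}
|\nabla v(\xi)|=o(|\xi|^{1-\alpha}),
\end{equation}
and we reach a contradiction.

\smallskip
{\it Step 3: under \eqref{deg}, $\vartheta(s)=o(|s|)$.} Call a small $s\neq0$ active if we are in case (i), or if we are in case (ii) and $s<0$. For active $s$, $\vartheta(s)$ is the length of the interval of the small $x>0$ such that $v(x,s)>0$. For the other small $s$, $\vartheta(s)=0$.

Fix $M\geq1$, and suppose that $\vartheta(s)\geq|s|/M$ for arbitrarily small active $s$. Put $r=|s|/M$. Since $v(r,0)<0\le v(r,s)$, there is an active $s_0$ with $|s_0|\le Mr$ and $v(r,s_0)=0$. Let $a$ be the measure of the set of the $s'$ such that $|s'|\le(M+1)r$ and $\frac r2\le\vartheta(s')\le2r$. By continuity, $a>0$.

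Consider the rectangle $\frac r2\le x\le2r$, $|s|\le(M+1)r$. For two points of this rectangle, the terms $j=0$ contribute at least $c_Mr^{-\alpha}$ to $P_m$, while the other terms are bounded. Hence, on the rectangle,
$$
-\partial_xv\geq c_Ma\,r^{-\alpha},\qquad|\nabla v|\le\epsilon_r\,r^{1-\alpha},\qquad\text{where }\epsilon_r\to0 .
$$
In particular $c_Ma\le\epsilon_rr$. The inequalities $v(\frac r2,s)>0>v(2r,s)$ hold at $s=s_0$, with a margin $\frac12c_Ma\,r^{1-\alpha}$. They persist when $s$ moves away from the origin by at most $c_Ma/(4\epsilon_r)\le r$. Therefore $a\geq c_Ma/(4\epsilon_r)$, which is impossible for small $r$.

\smallskip
{\it Step 4: exclusion of the cusp.} Let $H'$ be the part of $H$ in the neighborhood $|x|,|s|<\varrho$ of $p$ in the plane. By Step 3, for small $\varrho$ it lies in the cone $|\eta_2|\le\tau|\eta_1|$ of Lemma \ref{test}. The function
$$
f=v-\cN[\chi_{H'}]=\cN[\chi_{H\setminus H'}]+\frac\omega2|\xi|^2
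$$
is smooth near $0$, and it vanishes there with its gradient. As $\varrho\to0$, $\Delta f(0)$ tends to the quantity in \eqref{sign}.

Let $H''=H\cap\{|s|<\varrho\}$, which is the union of $H'$ and of its symmetric copies. By \eqref{psix}, $v-\psi[\chi_{H''}]$ is non-increasing in $|x|$. It differs from $f$ by $\cN[\chi_{H''\setminus H'}]$ and by an affine function of $\xi$. The first and second derivatives at $p$ of these two corrections tend to $0$ with $\varrho$. Hence $\partial_x^2f(p)\le o(1)$, and since $\nabla f(0)=0$, also $\partial_{\xi_2}^2f(0)\le o(1)$. We can therefore fix $\varrho$ so that $\partial_{\xi_1}^2f(0)>0$.

We now integrate along the positive $\xi_1$-axis. For small $T$, Lemma \ref{test} gives
$$
\int_0^Tt^{-1-\sigma}v(t)\,dt\geq cT^{2-\sigma}+cE_T,\qquad E_T\triangleq\int_{H'\cap\{\eta_1>0,\ |\eta|\le2T\}}|\eta|^{-\alpha-\sigma}\,d\eta .
$$
Here $E_T$ is finite and Fubini's theorem applies, because $\sigma>1$ and $\alpha+\sigma<2$. The point $\xi=t$ has coordinates $(0,s(t))$, where $s(t)$ is active and $-s'(t)\asymp1$. Either $v(t)\le0$, or $v$ vanishes at $(\vartheta(s(t)),s(t))$. So \eqref{deg} gives $v(t)\le o(1)\,t^{1-\alpha}\vartheta(s(t))$, and
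$$
\int_0^Tt^{-1-\sigma}v(t)\,dt\le o(1)\int_0^Tt^{-\alpha-\sigma}\vartheta(s(t))\,dt\le o(1)\,E_T\qquad(T\to0).
$$
The two bounds are incompatible.

\smallskip
{\it Step 5: conclusion.} Thus $v_r$ converges in $C^1_{\rm loc}$ to the non-zero profile $v_0$ of Step 2. In case (i), the zeros of $v_0$ are the edges of the two sectors. In case (ii), its zeros in $\{\xi_1\geq0\}$ are the edges of $S_{\beta_\alpha/2}$. On these edges $\partial_{\xi_2}v_0\neq0$. The implicit function theorem, applied to $v_r$ on $\{\frac12\le|\xi|\le2\}$, gives exactly one arc near each edge. Its tangent converges to the direction of the edge as $r\to0$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tips}]
The set $D$ is monotone and non-radial. Let $p=R(0)$. If $\nabla\Psi(p)\neq0$, the tip is regular. Assume that $\nabla\Psi(p)=0$. Each circle of radius slightly less than $|p|$ meets $\partial D$ at exactly one point with $0<x<\pi$, and $\Psi=\Psi(p)$ at this point. By \eqref{psix}, $D=\{v>0,\ y<y_p\}$ near $p$. Condition \eqref{sign} holds because $\omega=\Omega\geq0$, so Proposition \ref{local} (ii) applies.
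\end{proof}

\section{Study of the limiting problem}\label{sec5}

The \emph{limiting problem} is the case $m=\infty$, $\delta=\eps=0$. Its kernel is a function $G(x,t)$ of $x$ and $t=y-y'$, which is even in $t$ and satisfies $\partial_tG<0$ for $t>0$. In this section all constants depend on $\alpha$ only, and not on $L$.

\subsection{Mean value and oscillation}
We denote by a bar the mean value in $x$, and we write $\psi=\bar\psi+\tilde\psi$ and $G=\bar G+\tilde G$. By scaling,
\begin{equation}\label{mean}
\bar\psi(y)=\text{const}-c_1\int|y-y'|^{1-\alpha}\bar\rho(y')\,dy',\qquad c_1=\int_\RR\big(|x|^{-\alpha}-(1+x^2)^{-\alpha/2}\big)\,dx .
\end{equation}
For $|t|\geq1$, the second derivatives of $G$ are $O(|t|^{-1-\alpha})$. The same is true of $\tilde G$ and $\nabla\tilde G$, which have zero mean in $x$. Together with the local bounds of Lemma \ref{kernel}, this shows that $\tilde G$ and $\nabla\tilde G$ are integrable on the cylinder, that $\int_\TT|\tilde G|\,dx\le C$, and that $|\tilde G|\le Cw(t)$ with $w(t)=|t|^{-\alpha}(1+|t|)^{-1}$. Since $\tilde\psi=\tilde G*\rho$, we get
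\begin{equation}\label{tilde}
|\tilde\psi|+|\nabla\tilde\psi|\le C,\qquad|\tilde\psi|\le C\,w*\bar\rho,\qquad
\osc_x\psi\le C_1\big|\{y';\ \rho(\cdot,y')\text{ is not constant}\}\big| .
\end{equation}
We fix $C_1$ with some room. By Lemma \ref{kernel}, the last bound then holds on $\Sigma$ for finite $m$ as well, as soon as $m$ is large in terms of $L$.

For the straight layer $\rho=\chi_{\{|y|<d\}}$, formula \eqref{mean} gives $\Psi=-c_1d^{2-\alpha}F_0(y/d)$, where
$$
F_0(0)=0,\qquad F_0'(y)=|y+1|^{1-\alpha}-|y-1|^{1-\alpha}.
$$
This layer is a solution for $\mu=\mu(d)\triangleq c_1F_0(1)\,d^{2-\alpha}$, which is an increasing function of $d$.

\subsection{Symmetry and a priori bounds}

\begin{proposition}\label{limit}
Let $(\mu,0,\rho)$ solve the limiting problem, with $\rho\neq0$. Then $\Psi$ is even in $y$ and $\partial_y\Psi<0$ for $y>0$. Moreover $\rho=\chi_{\{|y|<h(x)\}}$, where $h$ is continuous, even and non-increasing on $[0,\pi]$. Either $h$ is a constant $d>0$ and $\mu=\mu(d)$, or
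$$
h(0)\le h_*\quad\text{and}\quad\mu\le\mu_*,
$$
where $h_*$ and $\mu_*$ depend only on $\alpha$.
\end{proposition}

\begin{proof}
By Lemma \ref{balance}, $\lambda=0$. So $\Psi$ differs from $\psi$ by a constant. It decreases with $|y|$ for $|y|\geq L$, and hence $\Psi\le-\mu$ outside $\Sigma$. We apply the method of moving planes in integral form, as in \cite{CLO}. Let $\rho^t(x,y)=\rho(x,2t-y)$. Say that $t$ is good if $\rho^t\geq\rho$ on $\{y>t\}$ and $\rho^t\not\equiv\rho$. Every $t\geq L$ is good, and $t=-L$ is not. We have
$$
\Psi(x,2t-y)-\Psi(x,y)=\iint_{y'>t}\big[G(x-x',y-y')-G(x-x',y+y'-2t)\big](\rho^t-\rho)\,dx'dy' .
$$
If $t$ is good, this is positive for $y>t$. Differentiating at $y=t$, we also find $\partial_y\Psi(\cdot,t)<0$. Since $\Psi$ is $C^1$, for $t'$ close to $t$ we still have $\Psi(x,2t'-y)>\Psi(x,y)$ when $t'<y\le L+1$. At almost every point where $\rho>0$ we have $\Psi\geq-\mu$, so $\Psi>-\mu$ and $\rho=1$ at the reflected point. Thus $t'$ is good.

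The set of good values is therefore open. Let $]t_0,\infty[$ be its unbounded component. The inequality $\rho^{t_0}\geq\rho$ on $\{y>t_0\}$ holds by continuity, and $t_0$ is not good. Hence $\rho^{t_0}\equiv\rho$. So $\Psi$ is symmetric about $y=t_0$, and $\partial_y\Psi<0$ for $y>t_0$. As $\partial_y\Psi(q)=0$, we get $t_0=0$. The description of $\rho$ follows, with $\Psi(x,h(x))=-\mu$.

Assume now that $h$ is not constant, and let $h_0=h(0)\geq1$. The function $\bar\rho$ is an average of functions $\chi_{]-t,t[}$ with $t\le h_0$. For $y\in[\frac{h_0}2,h_0]$ we have $(y+t)^{1-\alpha}-|y-t|^{1-\alpha}\geq c\,t\,h_0^{-\alpha}$. So \eqref{mean} gives $-\bar\psi'\geq cAh_0^{-\alpha}$ on this interval. Let $y_1=\max(h(\pi),\frac{h_0}2)<h_0$. Each of the lines $y=y_1$ and $y=h_0$ contains a point where $\Psi=-\mu$. Therefore
$$
cAh_0^{-\alpha}(h_0-y_1)\le2\sup_{h_0/2\le y\le h_0}|\tilde\psi| .
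$$
If $y_1=h(\pi)$, then $A\geq2\pi h_0$, and by the last bound in \eqref{tilde} the right-hand side is at most $C(h_0-y_1)$. If $y_1=\frac{h_0}2$, we use the second bound in \eqref{tilde}. Since $\bar\rho(y')\le CA/|y'|$, $w\in L^1$ and $w(t)\le C$ for $|t|\geq\frac14$, the right-hand side is at most $CA$. In both cases $h_0^{1-\alpha}\le C$. The bound on $\mu=\psi(\pi,0)-\psi(\pi,h(\pi))$ follows.
\end{proof}

\subsection{Thick layers}
The next lemma will give the value of the index. For $\eta\in]0,1[$ let
$$
\mathcal Q\triangleq\big\{\rho\in\mathcal R;\ \chi_{\{|y|<(1-\eta)d\}}\le\rho\le\chi_{\{|y|<(1+\eta)d\}}\big\}.
$$

\begin{lemma}\label{thick}
There is $\eta\in]0,1[$ such that, for all large $d$ and $L=2d$, every $\rho\in\mathcal Q$ satisfies
$$
\Psi[\rho]>-\mu(d)\ \text{ for }|y|\le(1-\eta)d,\qquad\Psi[\rho]<-\mu(d)\ \text{ for }(1+\eta)d\le|y|\le L .
$$
\end{lemma}

\begin{proof}
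By \eqref{mean} and \eqref{tilde}, $\Psi[\rho]=-c_1d^{2-\alpha}F(y/d)+O(d)$ on $\Sigma$, where
$$
F(y)=\int k(y,y')\bar\rho(y'd)\,dy',\qquad k(y,y')=|y-y'|^{1-\alpha}-|y'|^{1-\alpha}+(1-\alpha)\,y\,\frac{\operatorname{sgn}y'}{|y'|^{\alpha}} .
$$
The difference $\bar\rho(y'd)-\chi_{]-1,1[}(y')$ is supported within distance $\eta$ of $\pm1$. Near each of these points its $L^1$ norm is at most $2\eta$, and its integral lies in $[-\eta,\eta]$. Hence, uniformly for $|y|\le2$,
$$
|F(y)-F_0(y)|\le\eta\big(|k(y,1)|+|k(y,-1)|\big)+o(\eta).
$$
We have $k(1,1)=-\alpha$ and $k(1,-1)=2^{1-\alpha}-2+\alpha\le0$. So at $y=\pm1$ the bracket equals $2-2^{1-\alpha}$, which is strictly less than $2^{1-\alpha}=F_0'(1)$. Since $F_0$ is even and strictly increasing in $|y|$, for small $\eta$ we obtain
$$
F\le F_0(1)-c\eta\ \text{ for }|y|\le1-\eta,\qquad F\geq F_0(1)+c\eta\ \text{ for }1+\eta\le|y|\le2 .
$$
It remains to take $d^{1-\alpha}$ large compared with $1/\eta$.
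\end{proof}

We now fix $\eta$ and $d$ as in this lemma, with $d$ so large that
\begin{equation}\label{choice}
d>h_*,\qquad\mu_1\triangleq\mu(d)>\mu_*,\qquad c_1d^{1-\alpha}>2C_1,
\end{equation}
and we take $L=2d$. By Proposition \ref{limit}, a non-zero solution of the limiting problem with $\mu\le\mu_1$ has the following properties.
\begin{itemize}
\item[(a)] $\Psi<-\mu$ on $\{|y|=L\}$. If $\mu=\mu_1$, then $\rho=\chi_{\{|y|<d\}}$.
\item[(b)] If $\rho$ is independent of $x$, then $\mu=\mu(A/4\pi)>0$.
\item[(c)] $\Psi(0,0)>-\mu$, and $\partial_y\Psi\neq0$ for $y\neq0$.
\item[(d)] If $\Psi$ has a critical point in $\{\Psi\le-\mu\}$, then this point is $q$ and $\mu=0$.
\end{itemize}
Indeed, $\Psi(x,0)\geq0$, and by (b) the inequality is strict for $x\neq\pi$ when $\mu=0$. This gives (c) and (d).

\section{Global bifurcation}\label{sec6}

In this section we prove Theorem \ref{main}. Let $\delta_m=m^{-\alpha/2}$. We only consider $\eps$-solutions with
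\begin{equation}\label{range}
0\le\mu\le\mu_1,\qquad0\le\delta\le\delta_m,\qquad0\le\eps\le1/m,\qquad A\geq A_0 .
\end{equation}
Lemma \ref{kernel} has the following consequence, which we call the \emph{compactness principle}. Any sequence of such $\eps$-solutions with $m\to\infty$ has a subsequence converging to a non-zero solution of the limiting problem, and $\Phi\to\Psi$ in $C^1(\Sigma)$ along it. Arguing by contradiction, we can thus transfer the open properties in (a)--(d) to all large $m$.

\subsection{Construction of the continuum}
By Lemma \ref{balance} and $\gamma_m\asymp m^{1-\alpha}$, there is $c_2>0$ such that, for large $m$, solutions in the range \eqref{range} satisfy
\begin{equation}\label{signs}
\lambda<-c_2m^{-\alpha}\ \text{ if }\delta=0,\qquad\lambda>c_2m^{-\alpha}\ \text{ if }\delta=\delta_m .
\end{equation}
Fix $\lambda_0$ with $|\lambda_0|\le c_2m^{-\alpha}$, and $0<\eps\le1/m$. On $\mathcal X=[0,\delta_m]\times\mathcal R$ we define
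$$
\mathcal T(\mu,\delta,\rho)\triangleq\big(\Pi(\delta+\lambda_0-\lambda),\ \chi_{\{\Phi>-\ell\}}\big),
$$
where $\Pi$ is the projection onto $[0,\delta_m]$. Since $\partial_x\Phi<0$ for $0<x<\pi$, the set $\{\Phi=-\ell\}$ is negligible, and $\mathcal T$ is continuous with values in $\mathcal X$. Let $\mathcal U$ be the relatively open subset of $[0,\mu_1]\times\mathcal X$ defined by $\Phi<-\ell$ on $\{|y|=L\}$. The fixed points in $\overline{\mathcal U}$ are $\eps$-solutions, and they satisfy \eqref{range} by Lemma \ref{mass}. By (a), for large $m$ none of them lies on the boundary of $\mathcal U$.

We compute the index at $\mu=\mu_1$. Let $\mathcal V\subset\mathcal U_{\mu_1}$ be the open set of the pairs $(\delta,\rho)$ such that
$$
\Phi>-\mu_1\ \text{ for }|y|\le(1-\eta)d,\qquad\Phi<-\mu_1-\delta\ \text{ for }(1+\eta)d\le|y|\le L .
$$
By Lemma \ref{thick} and the compactness of $\mathcal Q$, for large $m$ the convex set $[0,\delta_m]\times\mathcal Q$ is contained in $\mathcal V$. By (a), all the fixed points of $\mathcal T(\mu_1,\cdot)$ in $\mathcal U_{\mu_1}$ belong to $\mathcal V$. Moreover $\mathcal T(\mu_1,\cdot)$ maps $\overline{\mathcal V}$ into $[0,\delta_m]\times\mathcal Q$. The linear homotopy to a constant map with value in this convex set has no fixed point on $\partial\mathcal V$. Hence the index equals $1$.

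Theorem \ref{browder} provides a compact connected set of fixed points joining $\mu=\mu_1$ to $\mu=0$. Now let $\eps\to0$ with $m$ fixed. A subsequence of these sets converges in the Hausdorff distance to a compact connected set $\mathcal K$ of solutions. It satisfies \eqref{range} and meets both $\{\mu=\mu_1\}$ and $\{\mu=0\}$. On $\mathcal K$ we have $\delta=\Pi(\delta+\lambda_0-\lambda)$. If $\delta=0$ this gives $\lambda\geq\lambda_0$, and if $\delta=\delta_m$ it gives $\lambda\le\lambda_0$. Both are excluded by \eqref{signs}. Therefore
\begin{equation}\label{onK}
\delta>0\quad\text{and}\quad\lambda=\lambda_0\qquad\text{on }\mathcal K .
\end{equation}

\subsection{Geometry of the solutions}\label{geom}
To an element of $\mathcal K$ we associate the open set
$$
D=\{(x,y)\in\Sigma;\ \Psi>-\ell\}.
$$
Since $\Psi(x,0)\geq0$ and $\delta>0$, the set $D$ contains the circles $\{y=y_1\}$ for small $y_1>0$. For the same reason, the level set $\{\Psi=-\ell\}$ is the disjoint union of two compact sets, contained in $\{y\le0\}$ and $\{y>0\}$, and $\Psi$ is constant on each of them. For large $m$, this level set avoids $\{|y|=L\}$ by (a). By (c), $D$ meets the axis $x=0$ along an interval. As $D$ is monotone and contains a circle, it is connected in the plane.

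Suppose that $\rho$ is independent of $x$. By (b), for large $m$ the parameter $\mu$ is bounded away from $0$. By (d), $\nabla\Psi\neq0$ on $\{\Psi=-\ell\}$. So $\rho=\chi_D$, and $D$ is an annulus with regular boundary.

Suppose now that $\rho$ depends on $x$. Then $\partial_x\Psi<0$ for $0<x<\pi$, so again $\rho=\chi_D$, and $D$ is non-radial. Let $p$ be a critical point of $\Psi$ in $\{\Psi=-\ell\}$. By (d) it is close to $q$, and hence $x_p=\pi$. We are in the setting of Section \ref{sec4}, with $H=\CC\setminus D$ and $\omega=\lambda_0/m$. Condition \eqref{sign} holds for large $m$, because $H$ contains $\{y>L\}$ and $\omega\to0$. There are two cases.
\begin{itemize}
\item If $y_p\neq0$, then $\ell$ is constant near $p$. By Proposition \ref{local} (i), $p$ is a crossing.
\item If $y_p=0$, then $p=q$ and $\mu=0$. Since $\delta>0$, the points near $q$ with $y>0$ belong to $D$. By Proposition \ref{local} (ii), $q$ is a corner at which $H$ fills a sector of opening $\beta_\alpha$.
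\end{itemize}
Conversely, if $\mu=0$ then $\rho$ depends on $x$, and the second case does occur. The singular points are isolated in the compact set $\{\Psi=-\ell\}$, so there are finitely many of them. It follows that $\partial D=\{\Psi=-\ell\}$ is a finite union of $C^1$ arcs, and that $D$ is a V-state with angular velocity $-\lambda_0/m$.

Let $\mathcal C$ be the family of the sets $D/m$. Weak convergence of characteristic functions to a characteristic function implies convergence in $L^1$, so $\mathcal C$ is compact and connected. In the original unit of time its elements rotate with the velocity
$$
\Omega=-\frac{C_\alpha}{2\pi}\,m^{\alpha-1}\lambda_0 ,
$$
which can be any number in an interval $[-c_0/m,c_0/m]$. This proves assertions (2) and (3) of Theorem \ref{main}.

Next we show that $D$ is an annulus when $\mu=\mu_1$ and $m$ is large. By (a), $\partial D$ consists of two graphs $y=h_1(x)$ and $y=h_2(x)$, close to $y=d$ and $y=-d$. Near these lines $|\partial_y\Psi|\geq c_1d^{1-\alpha}$. Since $\Psi$ is constant on each graph, \eqref{tilde} gives
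$$
c_1d^{1-\alpha}\osc h_j\le\sup_y\osc_x\Psi\le C_1(\osc h_1+\osc h_2),\qquad j=1,2 .
$$
By \eqref{choice}, both graphs are flat.

The annuli thus form a closed, non-empty and proper subset of the connected set $\mathcal K$. This subset cannot be open, so one of the annuli is a limit of non-radial elements.

Finally, the elements without singular points form an open proper subset of $\mathcal K$, on which the number of boundary curves is locally constant. The connected component of this subset which contains our annulus consists of doubly connected patches. In a compact connected metric space, the closure of any component of a proper open subset meets the complement of that subset. Hence the closure of this component contains a singular V-state, as stated in the third remark of the introduction.

\subsection{The bifurcation point}\label{bifpt}
Consider a sequence of non-radial elements of $\mathcal K$ converging to an annulus $\{y_2<y<y_1\}$. Their boundaries are $C^1$ graphs $y=h_j(x)$, monotone on $[0,\pi]$, with $h_j\to y_j$ uniformly. We differentiate the relation $\Psi(x,h_j(x))=\text{const}$ and use \eqref{psix}:
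$$
|\partial_y\Psi(x,h_j(x))|\,|h_j'(x)|=\sum_{i=1}^2\int_0^\pi P_m\big(x,x',h_j(x),h_i(x')\big)\,|h_i'(x')|\,dx' .
$$
The kernels are bounded by $C|x-x'|^{-\alpha}$ and converge uniformly away from the diagonal. The operators therefore converge in norm to a compact operator on $C([0,\pi])^2$. Dividing by $\max_i\|h_i'\|_{L^\infty}$, we obtain along a subsequence a non-zero limit $(g_1,g_2)$, with $g_j\geq0$, which solves the same system with $h_j$ replaced by $y_j$.

Multiply this system by $\sin x$ and integrate. Let $r_1>r_2$ be the radii of the annulus. The non-zero vector $\hat g_j=\int_0^\pi g_j\sin x\,dx$ satisfies
$$
\frac{|\partial_r\Psi(r_j)|}{r_j}\,\hat g_j=\sum_{i=1}^2K_m(r_j,r_i)\,\hat g_i,\qquad K_n(r,r')\triangleq\int_0^{2\pi}K(r-r'e^{i\varphi})\cos n\varphi\,d\varphi .
$$
We now dilate so that $r_1=1$ and $r_2=b$, restore the factor $\frac{C_\alpha}{2\pi}$ in $K$, and call $\Omega'$ the resulting angular velocity. By \cite[Sections 3.4 and 5.2]{HHH}, $K_n(1,b)=b\Lambda_n(b)$ for $0<b\le1$. Hence $K_n(b,b)=b^{-\alpha}\Lambda_n(1)$. The potential of the disc of radius $r'$ has radial derivative $-r'K_1(r,r')$. So
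$$
-\partial_r\Psi(1)=\Lambda_1(1)-b^2\Lambda_1(b)-\Omega',\qquad b^{-1}\partial_r\Psi(b)=\Omega'+b^{-\alpha}\Lambda_1(1)-\Lambda_1(b),
$$
and both quantities are positive. The system becomes
$$
\big(\Theta_m-b^2\Lambda_1(b)-\Omega'\big)\hat g_1=b\Lambda_m(b)\hat g_2,\qquad\big(\Omega'+b^{-\alpha}\Theta_m-\Lambda_1(b)\big)\hat g_2=b\Lambda_m(b)\hat g_1 .
$$
Its determinant vanishes, which means that $\Omega'$ solves \eqref{disp}. As $\Omega'=R^\alpha\Omega$, assertion (1) is proved.

\subsection{Absence of crossings for small $\alpha$}
Assertion (4) will follow from the next lemma.

\begin{lemma}\label{small}
There is an absolute constant $\alpha_0>0$ such that, for $\alpha\le\alpha_0$, for $m$ large in terms of $\alpha$ and for every element of $\mathcal K$, the function $\Psi$ has no critical point in $\{\Psi\le-\ell\}\setminus\{q\}$.
\end{lemma}

\begin{proof}
Let $\alpha\le\frac12$, and let $p\neq q$ be such a critical point. We use the coordinates $\xi=|\xi|e^{i\phi}$ of Section \ref{sec4}, centered at $q$, with $v=-\Psi$ and $H=\CC\setminus D$. Then \eqref{vform} holds, and $|\omega|\le\alpha$ for large $m$. Since $v(p)\geq\mu\geq0$, in the disc $B_1$ we have
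\begin{equation}\label{incl}
\{v>v(p),\ y<0\}\subset H\subset\{v\geq0\}.
\end{equation}
For $0<r\le1$ define
$$
M(r)=\Big(1+\frac\alpha2\Big)r^\alpha\int_{H\setminus B_r}|\eta|^{-2-\alpha}\cos(2\arg\eta)\,d\eta .
$$
The diagonal entries of $\nabla^2K(\eta)$ are $\alpha|\eta|^{-2-\alpha}\big(\frac\alpha2\pm(1+\frac\alpha2)\cos(2\arg\eta)\big)$. The off-diagonal ones have zero integral over $H\setminus B_r$, by symmetry. In the integral giving $\nabla v$, we replace the kernel by its linearization at $\xi=0$ for $|\eta|>r$. The error, the contribution of $B_r$ and the isotropic terms are all $O(\alpha r^{1-\alpha})$. Thus, for some absolute constant $C_*\geq1$,
\begin{equation}\label{saddle}
\big|\nabla v(\xi)-\alpha r^{-\alpha}M(r)(\xi_1,-\xi_2)\big|\le C_*\alpha\,r^{1-\alpha},\qquad|\xi|\le r .
\end{equation}
Set $M_0=100C_*$ and $\alpha_0=1/(4M_0)$, and let $\alpha\le\alpha_0$.

Assume that $|p|\le r\le1$ and $M(r)\geq M_0$. Since $\nabla v(p)=0$, \eqref{saddle} gives
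\begin{equation}\label{pclose}
|p|\le C_*r/M(r)\le r/100 .
\end{equation}
Integrating \eqref{saddle} from the origin, we then get $v(p)\le C_*\alpha r^{2-\alpha}$, and also
$$
\big|v(re^{i\phi})-\tfrac12\alpha r^{2-\alpha}M(r)\cos2\phi\big|\le C_*\alpha r^{2-\alpha}.
$$
By \eqref{incl}, the set $E=\{\phi;\ re^{i\phi}\in H\}$ is contained in $\{\cos2\phi\geq-\frac1{50}\}$, and it contains $\{|\phi|<\frac\pi4,\ \cos2\phi>\frac1{25}\}$. Hence $\int_E\cos2\phi\,d\phi\geq\frac12$. For almost every such $r$ we obtain
$$
rM'(r)=\alpha M(r)-\Big(1+\frac\alpha2\Big)\int_E\cos2\phi\,d\phi\le\alpha M(r)-\frac12 .
$$
This is negative when $M_0\le M(r)<2M_0$. Consequently, if $M(r_0)>M_0$ for some $r_0\in[|p|,1]$, then $M$ cannot drop to $M_0$ as $r$ decreases from $r_0$ to $|p|$. Taking $r=|p|$ in \eqref{pclose} gives a contradiction.

It remains to find $r_0$. Suppose that the lemma fails for a sequence $m\to\infty$. By the compactness principle and (d), along a subsequence $p\to q$ and the solutions converge to a solution of the limiting problem with $\mu=0$. For this solution $H=\{v>0\}$ almost everywhere, and Proposition \ref{local} (i) applies at $q$ with $m=\infty$. So its function $M(r)$ converges as $r\to0$ to the value for the double sector $\{|\xi_2|<|\xi_1|\}$, which is $(2+\alpha)/\alpha>M_0$. Fix $r_0\le1$ with $M(r_0)>M_0$ for the limiting solution. For large $m$ the same inequality holds along the sequence, and $|p|<r_0$. This completes the proof.
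\end{proof}

Let $\alpha\le\alpha_0$. By Lemma \ref{small} and Section \ref{geom} there are no crossings, so $\partial D$ is a finite union of disjoint Jordan curves. Every connected component of the complement of $D$ meets the axis $x=\pi$, up to symmetry. Suppose that the set $\{y\in[-L,L];\ \Psi(\pi,y)\le-\ell(y)\}$ had a component containing neither $-L$ nor $L$. It cannot be reduced to $\{0\}$, because of the shape of the corner. By Rolle's theorem, or by minimality if it is a single point, it would contain a critical point of $\Psi$ different from $q$. This is impossible. Hence the complement of $D$ has exactly two components, and $D$ is doubly connected. The proof of Theorem \ref{main} is complete.

\end{document}
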